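\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,textwidth=15cm,textheight=23cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Regularisation by Rough Fractional Noise\\ under H\"ormander's Condition}
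\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rough differential equations driven by fractional Brownian motion
with Hurst parameter $H\in(1/4,1/2]$, along smooth vector fields whose Lie
brackets of length at most $N$ span the state space. For a drift in
$\mathcal C^\gamma$ with $\gamma>1-1/(2NH)$, we prove strong existence and
path-by-path uniqueness. For periodic coefficients, the solutions form a flow
of $C^1$-diffeomorphisms that is stable under approximation of the drift. When
$N=1$, this carries the Catellier--Gubinelli condition over to multiplicative
noise with $H\in(1/4,1/3]$. When $N\ge2$, the result appears to be new even for
Brownian motion, for which the condition reads $\gamma>1-1/N$. Each frequency
of the drift is averaged along a flow that contains the lower frequencies. The
smoothing effect of this flow is obtained by splitting a Brownian motion off
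the noise and applying a subelliptic energy estimate.
\end{abstract}

\noindent\textbf{MSC2020 subject classification: }60H50, 60L20, 60G22, 35H20.

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $d,m\ge1$ and $H\in(1/4,1/2]$. This paper is about the equation
\begin{equation}\label{eq:main}
 dX_t=b(X_t)\,dt+\sum_{i=1}^mV_i(X_t)\,d\bB^i_t,\qquad t\in[0,1],
\end{equation}
in $\R^d$. The driver $\bB$ is the canonical rough path over an
$m$-dimensional fractional Brownian motion with Hurst parameter $H$. For
$H=1/2$, \eqref{eq:main} is a Stratonovich equation. The vector fields $V_i$
are smooth, while $b$ is only H\"older continuous or is a distribution.

The $V_i$ need not span $\R^d$. We only ask that their Lie brackets of length
at most $N$ do, so that $N=1$ is the elliptic case. The question is how much
regularity of $b$ is needed for well-posedness. The drift may point in any
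direction, so in general it cannot be removed by a change of measure.

\paragraph{Regularisation by noise.}
For additive Brownian noise, bounded measurable drifts give pathwise uniqueness
\cite{Zv,Ve}. They even give path-by-path uniqueness, that is, uniqueness among
all continuous solutions for almost every noise path \cite{Da}. For additive
fractional noise, Catellier and Gubinelli \cite{CG} found the condition
$b\in\mathcal C^\gamma$ with $\gamma>1-1/(2H)$. Stochastic sewing \cite{Le} has
since led to a broad theory around this condition \cite{GG}; see \cite{HR} for
its sharpness.

\paragraph{Multiplicative fractional noise.}
The canonical lift $\bB$ exists for $H>1/4$ \cite{CQ}. The results known to us
for \eqref{eq:main} with $H<1/2$ all assume ellipticity. Dareiotis and
Gerencs\'er \cite{DG} proved path-by-path uniqueness for $H>1/3$ and
$\gamma>\max\{0,1-1/(2H)\}$. Catellier and Duboscq \cite{CD} reached $H>1/4$
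under the condition $\gamma>\max\{0,3/2-1/(2H)\}$. Dareiotis, Gerencs\'er, L\^e
and Ling \cite{DGLL} obtained strong well-posedness for all $\gamma>1-1/(2H)$,
including distributions, when $H\in(1/3,1/2)$. Distributional drifts with
$H\in(1/4,1/3]$ are covered by none of these works. For the Brownian rough path
and integrable drifts, see \cite{HL}.

\paragraph{Degenerate noise.}
For Brownian noise, strong well-posedness with H\"older drifts is known for
kinetic equations \cite{Ch17,WZ} and for chains of equations \cite{CHM}. In
these models the noise is transmitted by a drift of prescribed triangular form.
Nam \cite{Na} treats a class of singular drifts on homogeneous Carnot groups.
We are not aware of a result for arbitrary bracket-generating vector fields and
arbitrary H\"older drifts, for any value of $H$.

\paragraph{Main results.}
We settle both questions under the single condition
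\begin{equation}\label{eq:threshold}
 \gamma>1-\frac1{2NH}.
\end{equation}
For periodic coefficients, Theorem~\ref{thm:main} gives strong existence,
path-by-path uniqueness and a flow of $C^1$-diffeomorphisms.
Theorem~\ref{thm:stability} shows that every smooth approximation of $b$ leads
to this flow. Theorem~\ref{thm:space} treats coefficients on $\R^d$ under local
assumptions. Proposition~\ref{prop:example} shows that uniqueness can fail for
$\gamma<1-1/(NH)$. Hence the regularity gained from the noise is of order
$1/(NH)$, although we do not prove that the constant in \eqref{eq:threshold} is
optimal for $N\ge2$.

\paragraph{Main difficulties and strategy.}
In a time $\tau$, the noise spreads a point by about $\tau^{NH}$ in the worst
direction. A component of $b$ with frequency $\lambda$ should therefore average
out after the time $\tau=\lambda^{-1/(NH)}$. However, the drift moves the point
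by about $\tau$, which exceeds the wavelength $1/\lambda$ when $NH>1$. The
driftless flow is then a poor approximation of the solution.

We borrow the remedy from Dareiotis, Haress and L\^e \cite{DHL}, who study
additive noise and a drift $F+b$ with $F$ smooth and superlinear. They do not
treat $F$ as a perturbation. They put it into a \emph{regularising flow},
restarted with a frozen input and a fresh noise, and prove smoothing estimates
for that flow. They then close the argument by playing Gaussian tails against a
Gr\"onwall factor. (The driftless nonlinear flow already serves as a reference
in \cite{DGLL}.) In our problem no $F$ is given, so we create one at each
scale. At frequency $\lambda$, the regularising flow contains all frequencies
of $b$ up to $\lambda^{1-\eps}$.

This flow has a large Lipschitz constant, and we have no sharp bound for its
Malliavin matrix. We therefore replace the integration by parts of \cite{DHL}
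by a different smoothing mechanism. On a window of length $\tau$, fractional
Brownian motion with $H\le1/2$ is the sum of a Brownian motion with diffusivity
$c\tau^{2H-1}$ and an independent remainder. With the remainder frozen, the
regularising flow is Markovian. Its drift enters the $L_2$ energy estimate only
through its gradient, whereas H\"ormander's condition damps the frequency
$\lambda$ at the sharp rate. Energy estimates play a similar role for
supercritical stable noise of index $a$ in \cite{CZZ}, where the threshold is
$1-a/2$. Sums of fractional and standard Brownian motions are studied in
\cite{Cher}, and freezing a rough part of the noise is familiar from
filtering \cite{CDFO}.

The proof has three steps. First, we show that the regularising flow averages a
dyadic block of $b$ to zero faster than any power of its frequency. Second, a
martingale argument in the spirit of \cite{Da} controls the linearised
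equation, which we read as a Young equation as in \cite{GG}. If $b$ is
truncated at frequency $2^n$, Gaussian tails and a union bound show that the
flow has Lipschitz constant $2^{o(n)}$. Third, the truncation error is a
negative power of $2^n$. A telescoping argument, as in \cite{Sh}, then shows
that every solution is the limit of the truncated flows.

\paragraph{Organisation of the paper.}
The results are stated in Section~\ref{sec:framework}.
Section~\ref{sec:prelim} collects the tools and proves the splitting of the
noise. The regularising flow is analysed in Section~\ref{sec:flow}, and the
truncated equations in Section~\ref{sec:apriori}. Section~\ref{sec:proofs}
completes the proofs.

\section{Framework and main results}\label{sec:framework}

\subsection{Notation}

Let $\mathcal W$ be a two-sided $m$-dimensional Wiener process with completed
filtration $(\mathcal F_t)$, and write $\EE^s=\EE[\,\cdot\mid\mathcal F_s]$.
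The fractional Brownian motion $B$ is given by the Mandelbrot--Van Ness
formula. Thus, for $s\le t$,
\begin{equation}\label{eq:MvN}
 B_t-B_s=\bar B^s_t+c_H\int_s^t(t-r)^{H-\frac12}\,d\mathcal W_r,
\end{equation}
where $\bar B^s$ is $\mathcal F_s$-measurable. Fix $p\in(1/H,4)$. The
homogeneous $p$-variation norm of a geometric rough path $\mathbf x$ on an
interval $I$ is denoted by $\|\mathbf x\|_I$. The $\beta$-H\"older seminorm of
a path $L$ is denoted by $[L]_\beta$.

We write $\mathcal C^\gamma$ for the Besov space $B^\gamma_{\infty,\infty}$,
and $\|\cdot\|_{C^\ell}$ for the sum of the supremum norms of the derivatives
of orders $0,\ldots,\ell$. Periodic means $\Z^d$-periodic. The norms of $L_2$
and of the Sobolev spaces $\mathsf H^a$ are taken on the torus $\R^d/\Z^d$. The
pull-back of a vector field $g$ by a diffeomorphism $\Theta$ is
\[
 \Theta^*g:=(\nabla\Theta)^{-1}\,g\circ\Theta,
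 \qquad\text{so that}\qquad
 (\Theta_2\circ\Theta_1)^*=\Theta_1^*\Theta_2^*.
\]

\subsection{Definition of a solution}

Let $\phi_{s,t}$ be the flow of \eqref{eq:main} with $b=0$, and put
$\phi_t:=\phi_{0,t}$. For continuous $b$, set
\[
 \mathcal A_{s,t}:=\int_s^t\phi_{s,r}^*b\,dr.
\]
For $b\in\mathcal C^\gamma$ with $\gamma\le0$, let $\mathcal A$ be the limit in
probability of these integrals along smooth vector fields that are bounded in
$\mathcal C^\gamma$ and converge to $b$ as distributions.
Lemma~\ref{lem:averaged} shows that, under our assumptions, the limit exists
and does not depend on the approximation. For non-periodic coefficients,
$\phi_{s,t}$ and $\mathcal A_{s,t}$ are used only on compact sets and for small
$t-s$; see Section~\ref{sec:space}.

\begin{definition}[Solution]\label{def:solution}
Fix a realisation of the noise. A continuous path $X$ is a solution of
\eqref{eq:main} on a time interval if, for some $\eta>0$,
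\begin{equation}\label{eq:def}
 \phi_{s,t}^{-1}(X_t)=X_s+\mathcal A_{s,t}(X_s)+O\big((t-s)^{1+\eta}\big)
 \qquad\text{as }t-s\downarrow0,
\end{equation}
uniformly on compact subintervals.
\end{definition}

No adaptedness is required. When $\gamma>0$, \eqref{eq:def} says that
$Z_t=\phi_t^{-1}(X_t)$ solves the ordinary equation
$\dot Z_t=(\phi_t^*b)(Z_t)$. This is the flow formulation of \eqref{eq:main}
used in \cite{RSch,CD}. When $H=1/2$, the It\^o--Wentzell formula shows that
the adapted solutions are the usual Stratonovich solutions.

\subsection{Structural assumptions}

\begin{assumption}[H\"ormander's condition]\label{ass:V}
The vector fields $V_1,\ldots,V_m$ are smooth. For some $N\ge1$, the brackets
$[V_{i_1},[V_{i_2},\ldots,V_{i_\ell}]\ldots]$ with $1\le\ell\le N$ span $\R^d$
at every point.
\end{assumption}

\begin{assumption}[Singular drift]\label{ass:b}
The drift $b$ belongs to $\mathcal C^\gamma_{\rm loc}(\R^d;\R^d)$ for some
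$\gamma$ satisfying \eqref{eq:threshold}.
\end{assumption}

Since $H>1/4$, the exponent $\gamma$ is larger than $-1$, and it is positive
unless $N=1$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $H\in(1/4,1/2]$, and let $V_1,\ldots,V_m,b$ be periodic and satisfy
Assumptions~\ref{ass:V} and~\ref{ass:b}. Almost surely, for all
$0\le s<T\le1$ and all $x\in\R^d$, equation \eqref{eq:main} has exactly one
solution $t\mapsto\Phi_{s,t}(x)$ on $[s,T]$ with $X_s=x$. The maps $\Phi_{s,t}$
form a flow of $C^1$-diffeomorphisms, and $\Phi_{s,t}$ is measurable with
respect to the completed $\sigma$-field of $(B_r)_{0\le r\le t}$.
\end{theorem}

\begin{theorem}[Stability]\label{thm:stability}
In the setting of Theorem~\ref{thm:main}, let $b^{(i)}$ be periodic drifts that
are bounded in $\mathcal C^\gamma$ and converge to $b$ as distributions. Then
the corresponding flows satisfy
\[
 \sup_{0\le s\le t\le1}\|\Phi^{(i)}_{s,t}-\Phi_{s,t}\|_\infty\longrightarrow0
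 \qquad\text{in probability}.
\]
\end{theorem}

\begin{theorem}[The whole space]\label{thm:space}
Let $H\in(1/4,1/2]$, and let Assumptions~\ref{ass:V} and~\ref{ass:b} hold.
Almost surely, for every $x\in\R^d$, equation \eqref{eq:main} has exactly one
maximal solution with $X_0=x$. It is adapted to $B$, and it either exists on
$[0,1]$ or leaves every compact set. It exists on $[0,1]$ if
$V_i\in C_b^\infty$, $b\in\mathcal C^\gamma(\R^d;\R^d)$, and either $\gamma>0$
or the $V_i$ are uniformly elliptic.
\end{theorem}

\begin{proposition}[Non-uniqueness]\label{prop:example}
Let $0<\gamma<1-1/(NH)$ and $d=m=2$. Take $V_1=\partial_1$,
$V_2=x_1^{N-1}\partial_2$ and
$b(x)=\operatorname{sgn}(x_2)|x_2|^\gamma\partial_2$. Then
Assumption~\ref{ass:V} holds, but \eqref{eq:main} has two adapted solutions
starting at the origin that are almost surely distinct.
\end{proposition}

\begin{remark}[Examples]
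For elliptic noise and $H=3/10$, the theorems apply to all distributions of
regularity $\gamma>-2/3$. On the Heisenberg group, $N=2$, and any drift of
Euclidean H\"older regularity $\gamma>1-1/(4H)$ is allowed, including a drift
along the centre. For Brownian motion this means $\gamma>1/2$.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:space}, the coefficients are periodic. Constants $C$ may
depend on $d,m,H,p,N,\gamma$, on an upper bound for $\|b\|_{\mathcal C^\gamma}$,
on the $C^\ell$-norms of the $V_i$, and on the constant in \eqref{eq:subell}.

\subsection{Rough flows and Gaussian rough paths}

We use the following standard results from \cite[Chapters 10--12, 14, 15
and 17]{FV}.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} A geometric $p$-rough path $\mathbf x$ on $I$ generates, along
the $V_i$, a flow $\psi_{s,t}$ of smooth diffeomorphisms. If
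$\|\mathbf x\|_I\le M$, then for every $\ell$,
\[
 \|\nabla\psi_{s,t}\|_{C^\ell}+\|\nabla(\psi_{s,t}^{-1})\|_{C^\ell}\le C_{\ell,M},
 \qquad
 \|\psi_{s,t}-\mathrm{id}\|_\infty\le C_M\|\mathbf x\|_{[s,t]}.
\]
The flow and its derivatives depend continuously on $\mathbf x$, also in the
presence of a smooth drift. For the Stratonovich lift of a continuous
semimartingale, it is the Stratonovich flow.

\item\label{R2} The flow with an additional smooth drift $c$ equals
$\psi_{u,t}\circ Z_{s,t}\circ\psi_{u,s}^{-1}$ for any $u\le s$, where $Z$ is
the flow of $\dot z=(\psi_{u,r}^*c)(z)$. This is the chain rule for smooth
$\mathbf x$, and it extends by continuity.

\item\label{R3} Fix $\rho\in(1/(2H),p/2)$. A centred continuous Gaussian
process with independent components, whose covariance has finite
two-dimensional $\rho$-variation, has a canonical lift. The moments of its
$p$-variation norm are bounded in terms of this $\rho$-variation. This applies
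to $B$ and to Brownian motion, and $\bB$ is almost surely $1/p$-H\"older. The
joint covariance of such a process and its piecewise linear interpolation has
$\rho$-variation bounded independently of the partition. Finally, let
$(X^\nu,X)$ be jointly Gaussian with independent pairs of components. If their
joint covariances are bounded in $\rho$-variation and
$\sup_t\EE|X^\nu_t-X_t|^2\to0$, then the lifts converge in $p$-variation, in
probability.
\end{enumerate}

\subsection{Splitting off a Brownian motion}

\begin{lemma}\label{lem:split}
There exists $c_0=c_0(H)>0$ with the following property. Let
$I=[s,s+2\tau]\subset[0,1]$ and $\kappa:=c_0\tau^{2H-1}$. On an extension of
the probability space, there is a Wiener process $W$ on $I$, with $W_s=0$, that
is independent of the pair $(\mathcal F_s,\tilde B)$, where
\[
 \tilde B_t:=B_t-B_s-\sqrt\kappa\,W_t,\qquad t\in I.
\]
Let $\tilde B^\nu$ be the $\nu$-th dyadic piecewise linear interpolation of
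$\tilde B$, and let $\tilde\bB^\nu$ be its lift. Then the lifts of
$\tilde B^\nu+\sqrt\kappa W$ converge to $\bB$ on $I$ in probability, and for
every $q\ge1$,
\begin{equation}\label{eq:bad}
 \PP(\|\bB\|_I>1)+\sup_\nu\PP(\|\tilde\bB^\nu\|_I>1)\le C_q\tau^q.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal I^a$ be the Riemann--Liouville integral of order $a\ge0$ based at
$s$, with $\mathcal I^0=\mathrm{id}$. Define an operator on $L_2(I)$ by
\[
 T:=\frac{\sqrt\kappa}{c_H\Gamma(H+\frac12)}\,\mathcal I^{\frac12-H}.
\]
Young's convolution inequality gives $\|T\|\le C\sqrt\kappa\,\tau^{1/2-H}$,
which is at most one if $c_0$ is small. Take a Wiener process $\mathcal W'$
independent of $\mathcal W$, and define $W$ componentwise by
\[
 \int_Ig\,dW:=\int_ITg\,d\mathcal W+\int_I(1-T^*T)^{1/2}g\,d\mathcal W',
 \qquad g\in L_2(I).
\]
The right-hand side has variance $\|g\|_{L_2(I)}^2$, so $W$ is a Wiener process
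independent of $\mathcal F_s$. By \eqref{eq:MvN}, the covariance of a component
of $B_t-B_s$ with the same component of $\int_Ig\,dW$ is
\[
 c_H\Gamma(H+\tfrac12)\,(\mathcal I^{H+\frac12}Tg)(t)=\sqrt\kappa\int_s^tg(r)\,dr.
\]
Hence $\tilde B$ and $W$ are uncorrelated. All processes are jointly Gaussian,
so the asserted independence follows.

The covariance of $\tilde B$ is that of $B-B_s$ minus $\kappa$ times that of
$W$. It therefore has finite $\rho$-variation, and the law of
$\tau^{-H}\tilde B_{s+\tau\,\cdot}$ does not depend on $s$ or $\tau$. By
\ref{R3}, all moments of $\tau^{-H}\|\bB\|_I$ and
$\tau^{-H}\|\tilde\bB^\nu\|_I$ are bounded, and Markov's inequality gives
\eqref{eq:bad}. The convergence is the last statement of \ref{R3}.
\end{proof}

\subsection{Subelliptic and Young estimates}

Assumption~\ref{ass:V} is used only through the subelliptic estimate of
H\"ormander \cite{Ho}, with the sharp exponent of Rothschild and Stein
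\cite{RS}. For smooth periodic $f$,
\begin{equation}\label{eq:subell}
 \|f\|_{\mathsf H^{1/N}}^2\le C\Big(\sum_{i=1}^m\|V_i\cdot\nabla f\|_{L_2}^2+\|f\|_{L_2}^2\Big).
\end{equation}

We also need two facts from Young integration \cite{FH,FV}. The first is the
sewing lemma. If $\Xi$ is continuous and
$|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le K(t-s)^{1+\eta}$ for $s\le u\le t$, then
the Riemann sums of $\Xi$ over $[s,t]$ converge, and their limit is within
$C_\eta K(t-s)^{1+\eta}$ of $\Xi_{s,t}$. The second concerns a matrix-valued
$\beta$-H\"older path $L$ on a subinterval of $[0,1]$, with $\beta>1/2$. The
solution of $dJ=dL\,J$ started at the identity satisfies
\begin{equation}\label{eq:young}
 \sup_t\big(|J_t|+|J_t^{-1}|\big)\le C\exp\big(C[L]_\beta^{1/\beta}\big).
\end{equation}
Moreover, $J$ and $J^{-1}$ are Lipschitz functions of $L$ on sets bounded in
$[\,\cdot\,]_\beta$.

\section{The regularising flow}\label{sec:flow}

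After decreasing $\gamma$ if necessary, we assume that $\gamma\in(-1,1)$ and
$\gamma\ne0$. By \eqref{eq:threshold}, we can fix $\eps\in(0,1/2)$ and then
$\beta$ such that
\[
 \hat H:=\frac{NH}{1-2\eps}
 \quad\text{satisfies}\quad
 2(1-\gamma)+\eps<\frac1{\hat H},
 \qquad\text{and}\qquad
 \frac12<\beta<1-(1-\gamma)\hat H.
\]
For $j\ge0$, define a frequency, a cut-off and a time scale by
\[
 \lambda_j:=2^j,\qquad \mu_j:=\lambda_j^{1-\eps},\qquad
 \tau_j:=\big\lceil\lambda_j^{1/\hat H}\big\rceil^{-1}.
\]
Then $\frac12\le\tau_j\lambda_j^{1/\hat H}\le1$. Hence there exists
$\varrho\in(0,1/2]$, with $\varrho\le\gamma$ if $\gamma>0$, such that
\begin{equation}\label{eq:exponents}
 \lambda_j^{1-\gamma}\tau_j^{1-\beta}\le\lambda_j^{-2\varrho},
 \qquad
 \lambda_j^{2(1-\gamma)+\eps}\tau_j\le\lambda_j^{-2\varrho}.
\end{equation}
In particular, $\lambda_j^{1-\gamma}\tau_j\le1$.

Let $b=\sum_{j\ge0}b_j$ be a Littlewood--Paley decomposition. For $j\ge1$, the
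Fourier modes of $b_j$ lie in $\{\lambda_j/2\le|\xi|\le2\lambda_j\}$. Put
\[
 \bar b_j:=\sum_{i:\,2^i\le\mu_j}b_i\quad\text{if }\gamma>0,
 \qquad\qquad
 \bar b_j:=0\quad\text{if }\gamma<0.
\]
Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
 \|b_j\|_{C^\ell}\le C_\ell\lambda_j^{\ell-\gamma}\quad(\ell\ge0),
 \qquad
 \|\bar b_j\|_{C^\ell}\le C_\ell\mu_j^{\ell-\gamma}\quad(\ell\ge1).
\end{equation}
The \emph{regularising flow} $\bar\Phi^j$ is the flow of \eqref{eq:main} with
$b$ replaced by $\bar b_j$. The aim of this section is the following result.

\begin{proposition}[Estimates for the regularising flow]\label{prop:flow}
Let $j\ge1$, $I=[s,s+2\tau_j]\subset[0,1]$ and $t\in[s+\tau_j,s+2\tau_j]$. Set
$G:=\{\|\bB\|_I\le1\}$ and $F:=(\bar\Phi^j_{s,t})^*b_j$. Then
\begin{equation}\label{eq:F-size}
 \ind_G\|F\|_{C^\ell}\le C\lambda_j^{\ell-\gamma},\qquad\ell\in\{0,1\},
\end{equation}
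and, for every $q\ge1$,
\begin{equation}\label{eq:F-mean}
 \Big(\EE\,\big\|\EE^s[\ind_GF]\big\|_{C^1}^q\Big)^{1/q}\le C_q\lambda_j^{-q}.
\end{equation}
\end{proposition}

In the rest of this section we fix $j,s,t$, and we drop the index $j$ from
$\lambda,\mu,\tau$ and $\bar b$.

\subsection{Pathwise estimates}

\begin{lemma}\label{lem:pathwise}
Let $(\psi_r)_{r\in I}$ be a continuous family of diffeomorphisms with
$\|\nabla\psi_r\|_{C^2}+\|\nabla(\psi_r^{-1})\|_{C^2}\le M$. Let $\bar Z$ be
the flow of $\dot z=(\psi_r^*\bar b)(z)$. Then, for $r\in I$,
\[
 \big\|(\nabla\bar Z_{s,r})^{\pm1}-I_d\big\|_\infty\le C_M\lambda^{1-\gamma}\tau,
 \qquad
 \|\nabla^2\bar Z_{s,r}\|_\infty\le C_M\lambda^{2-\gamma}\tau.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bernstein}, $\|\psi_r^*\bar b\|_{C^\ell}\le C_M\lambda^{\ell-\gamma}$
for $\ell=1,2$. Apply Gr\"onwall's inequality to the first two variational
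equations, and use $\lambda^{1-\gamma}\tau\le1$.
\end{proof}

\subsection{Decay for a frozen input}

Let $\kappa$ and $W$ be as in Lemma~\ref{lem:split}. For a deterministic
piecewise linear path $w$ on $I$, let $\Phi^w$ be the flow of
\[
 dX_r=\bar b(X_r)\,dr+\sum_iV_i(X_r)\,dw^i_r+\sqrt\kappa\sum_iV_i(X_r)\circ dW^i_r.
\]

\begin{lemma}\label{lem:frozen}
Suppose that the lift of $w$ satisfies $\|\mathbf w\|_I\le1$. Then, for every
$q\ge1$ and with constants independent of $w$,
\[
 \EE\big\|(\Phi^w_{s,t})^*b_j\big\|_{C^1}^2\le C\lambda^C,
 \qquad
 \big\|\EE\,(\Phi^w_{s,t})^*b_j\big\|_{C^1}\le C_q\lambda^{-q}.
\]
\end{lemma}

\begin{proof}
Let $\psi_r$ be the driftless flow driven by $w$ from time $s$. By \ref{R1},
the derivatives of $\psi_r$ and $\psi_r^{-1}$ of each positive order are
bounded independently of $w$. Put $a_r:=\psi_r^*\bar b$ and
$\sigma_{i,r}:=\psi_r^*V_i$. These fields are Lipschitz in time, and
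\begin{equation}\label{eq:coeff}
 \|a_r\|_{C^\ell}\le C_\ell\mu^{\ell-\gamma},\qquad
 \|\sigma_{i,r}\|_{C^\ell}\le C_\ell,\qquad\ell\ge1.
\end{equation}
Let $\Psi$ be the flow of
$dY=a_r(Y)\,dr+\sqrt\kappa\sum_i\sigma_{i,r}(Y)\circ dW^i$. For $r\in[s,t]$,
define
\[
 \Theta_r:=\psi_t\circ\Psi_{r,t},\qquad u_r:=\EE\,\Theta_r^*b_j.
\]
The chain rule gives $\Theta_s=\Phi^w_{s,t}$, so we have to estimate $u_s$.

\smallskip\noindent\emph{Step 1: moments.}
Write the equation for $\Psi$ in It\^o form. Rescale time by $\tau^{-1}$ and
space by $\mu$. By \eqref{eq:coeff}, the derivatives of order $\ell\ge1$ of the
rescaled drift are bounded by $C_\ell(\mu^{1-\gamma}\tau+\kappa\tau)$. Those of
the rescaled diffusion coefficients are bounded by $C_\ell\sqrt{\kappa\tau}$.
Both quantities are at most $C_\ell$, since $\kappa\tau=c_0\tau^{2H}$. The
standard moment bounds for the variational equations \cite[Chapter 4]{Ku}
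involve only these derivatives. Undoing the scaling and composing with $\psi_t$,
we get, for all $\ell,q\ge1$,
\begin{equation}\label{eq:moments}
 \sup_{r,x}\EE\Big[\big|(\nabla\Theta_r(x))^{-1}\big|^q
 +\big|\mu^{1-\ell}\nabla^\ell\Theta_r(x)\big|^q\Big]\le C_{\ell,q}.
\end{equation}
Together with \eqref{eq:bernstein}, this gives
\begin{equation}\label{eq:Hk}
 \EE\|\Theta_r^*b_j\|_{\mathsf H^\ell}^2\le C_\ell\lambda^{2(\ell-\gamma)},\qquad\ell\ge0.
\end{equation}
The first assertion follows by Sobolev embedding.

\smallskip\noindent\emph{Step 2: low frequencies.}
Let $\Pi$ be the projection onto the Fourier modes $|\xi'|\le\mu$. For such a
mode,
\[
 \hat u_r(\xi')=\sum_\xi\EE\int_{[0,1]^d}e^{2\pi i\xi\cdot\Theta_r(x)}\,
 e^{-2\pi i\xi'\cdot x}\,(\nabla\Theta_r(x))^{-1}\hat b_j(\xi)\,dx,
\]
where $\lambda/2\le|\xi|\le2\lambda$. The integrand is periodic, because
$\Theta_r-\mathrm{id}$ is. The operator
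$(2\pi i|\xi|^2)^{-1}\big((\nabla\Theta_r)^{-1}\xi\big)\cdot\nabla$ leaves
$e^{2\pi i\xi\cdot\Theta_r}$ unchanged. Integrate by parts $q$ times with this
operator. The resulting integrand is bounded by $(\mu/\lambda)^q|\hat b_j(\xi)|$
times a polynomial in the quantities that appear in \eqref{eq:moments}. We have
$\mu/\lambda=\lambda^{-\eps}$ and $|\hat b_j(\xi)|\le C\lambda^{-\gamma}$, and
there are at most $C\lambda^{2d}$ pairs $(\xi,\xi')$. As $q$ is arbitrary,
\begin{equation}\label{eq:low}
 \sup_r\|\Pi u_r\|_{L_2}\le C_q\lambda^{-q},\qquad q\ge1.
\end{equation}

\smallskip\noindent\emph{Step 3: energy estimate.}
Let $\mathcal L_\sigma g:=\sigma\cdot\nabla g-(\nabla\sigma)g$ be the Lie
derivative, and set
$\mathcal G_r:=\mathcal L_{a_r}+\frac\kappa2\sum_i\mathcal L_{\sigma_{i,r}}^2$.
For smooth $g$ and $r\le r'$, It\^o's formula for pull-backs
\cite[Section 4.9]{Ku} gives
\[
 \EE\,\Psi_{r,r'}^*g=g+\int_r^{r'}\EE\,\Psi_{r,v}^*\mathcal G_vg\,dv.
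\]
The flow property and the independence of the increments of $W$ give
$u_r=\EE\,\Psi_{r,r'}^*u_{r'}$. Hence $\partial_ru_r=-\mathcal G_ru_r$, with
$u_t=\psi_t^*b_j$.

The $L_2$-adjoint of $\mathcal L_\sigma$ is $-\mathcal L_\sigma$ plus a
multiplication operator of norm at most $C\|\nabla\sigma\|_\infty$. Therefore
\[
 \langle u,\mathcal L_{a_r}u\rangle\le C\mu^{1-\gamma}\|u\|_{L_2}^2,
 \qquad
 \langle u,\mathcal L_{\sigma_{i,r}}^2u\rangle
 \le-\tfrac14\|\sigma_{i,r}\cdot\nabla u\|_{L_2}^2+C\|u\|_{L_2}^2.
\]
Next, $\sigma_{i,r}\cdot\nabla(f\circ\psi_r)=(V_i\cdot\nabla f)\circ\psi_r$.
Composition with $\psi_r^{\pm1}$ is uniformly bounded on $L_2$ and on
$\mathsf H^1$, and hence on $\mathsf H^{1/N}$. So \eqref{eq:subell} holds with
$\sigma_{i,r}$ in place of $V_i$, with a uniform constant. We apply it to each
component of $u_r$, and we use
$\|u\|_{\mathsf H^{1/N}}^2\ge\mu^{2/N}(\|u\|_{L_2}^2-\|\Pi u\|_{L_2}^2)$. This
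gives
\[
 -\frac d{dr}\|u_r\|_{L_2}^2
 \le-\Gamma\|u_r\|_{L_2}^2+\Gamma\|\Pi u_r\|_{L_2}^2+\frac C\tau\|u_r\|_{L_2}^2,
 \qquad\Gamma:=c\,\kappa\,\mu^{2/N}.
\]
The choice of $\tau$ and $\mu$ yields
\[
 \Gamma\tau=c\,c_0\,\tau^{2H}\mu^{2/N}
 \ge c'\lambda^{-2(1-2\eps)/N}\lambda^{2(1-\eps)/N}=c'\lambda^{2\eps/N}.
\]
Since $\tau\le t-s\le2\tau$, integrating backwards from $t$ and using
\eqref{eq:low} gives
\[
 \|u_s\|_{L_2}^2\le C\lambda^{-2\gamma}e^{-c'\lambda^{2\eps/N}}
 +C\sup_r\|\Pi u_r\|_{L_2}^2\le C_q\lambda^{-q}
\]
for every $q$. Finally, fix an integer $\ell>1+d/2$. Then
$\|u_s\|_{C^1}^2\le C\|u_s\|_{L_2}\|u_s\|_{\mathsf H^{2\ell}}$, and the second
assertion follows from \eqref{eq:Hk}.
\end{proof}

\subsection{Proof of the regularising-flow estimates}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
By \ref{R2}, $\bar\Phi^j_{s,t}=\phi_{s,t}\circ\bar Z_{s,t}$, where $\bar Z$ is
as in Lemma~\ref{lem:pathwise} with $\psi_r=\phi_{s,r}$. On $G$, that lemma and
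\ref{R1} show that $(\nabla\bar\Phi^j_{s,t})^{\pm1}$ is bounded by $C$ and that
$\nabla^2\bar\Phi^j_{s,t}$ is bounded by $C\lambda$. Now \eqref{eq:F-size}
follows from \eqref{eq:bernstein}.

For \eqref{eq:F-mean}, we work on the extension given by Lemma~\ref{lem:split}.
Let $F^\nu$ be $(\Phi^w_{s,t})^*b_j$ evaluated at $w=\tilde B^\nu$, and let
$G_\nu:=\{\|\tilde\bB^\nu\|_I\le1\}$. By Lemma~\ref{lem:split} and \ref{R1},
$F^\nu\to F$ in $C^1$, in probability. Since $W$ is independent of
$(\mathcal F_s,\tilde B)$, Lemma~\ref{lem:frozen} gives
\begin{equation}\label{eq:Fnu}
 \EE\big[\ind_{G_\nu}\|F^\nu\|_{C^1}^2\big]\le C\lambda^C,
 \qquad
 \big\|\EE^s[\ind_{G_\nu}F^\nu]\big\|_{C^1}\le C_q\lambda^{-q}.
\end{equation}
We decompose
\[
 \ind_GF=\ind_{G_\nu}F^\nu-\ind_{G^c\cap G_\nu}F^\nu
 +\ind_{G\cap G_\nu^c}F+\ind_{G\cap G_\nu}(F-F^\nu).
\]
The conditional mean of the first term is controlled by \eqref{eq:Fnu}. In
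$L_1(\Omega;C^1)$, the second and third terms are at most $C_q\lambda^{-q}$ for
every $q$, by \eqref{eq:bad}, \eqref{eq:F-size}, \eqref{eq:Fnu} and the
Cauchy--Schwarz inequality. The last term tends to zero in probability and is
bounded in $L_2(\Omega;C^1)$, so it tends to zero in $L_1(\Omega;C^1)$. Hence
$\EE\|\EE^s[\ind_GF]\|_{C^1}\le C_q\lambda^{-q}$ for every $q$. Interpolation
with the deterministic bound \eqref{eq:F-size} proves \eqref{eq:F-mean}.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Let $b^n:=\sum_{j\le n}b_j$. We denote by $Z^n_{s,t}$ the flow of
\[
 \dot z=(\phi_t^*b^n)(z),
\]
and we write $Z^n_t:=Z^n_{0,t}$. By \ref{R2}, the flow of \eqref{eq:main} with
drift $b^n$ is $\phi_t\circ Z^n_{s,t}\circ\phi_s^{-1}$. We show that the
Lipschitz constant of $Z^n$ grows more slowly than any power of $2^n$.

\begin{notation}\label{not:C}
For $M\ge1$ and $t\in[0,1]$, let $\Omega_M(t)\in\mathcal F_t$ be the event that
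$\|\bB\|_{[u,v]}\le M(v-u)^{1/p}$ for all $0\le u<v\le t$. Put
$\Omega_M:=\Omega_M(1)$, so that $\PP(\Omega_M)\to1$ as $M\to\infty$. A bold
$\bC$ stands for a non-negative random variable, which may change from line to
line, such that
\[
 \EE[\bC^q\ind_{\Omega_M}]\le C_{q,M}\qquad\text{for all }q,M\ge1.
\]
Such variables are almost surely finite, and they are tight uniformly over
drifts bounded in $\mathcal C^\gamma$. We write $C(\omega)$ for a constant that
is only known to be almost surely finite.
\end{notation}

By \ref{R1} and \eqref{eq:bernstein},
\begin{equation}\label{eq:trivial}
 \|\phi_r^*b_j\|_{C^\ell}\le\bC\lambda_j^{\ell-\gamma},\qquad\ell\in\{0,1,2\}.
\end{equation}

\subsection{A martingale estimate}

Fix $j\ge1$ and put $t_k:=k\tau_j$. Let $\bar Z^j$ be the flow of
$\dot z=(\phi_r^*\bar b_j)(z)$. For $1\le k<1/\tau_j$, define the random vector
field
\begin{equation}\label{eq:Y}
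 Y_{j,k}:=\int_{t_k}^{t_{k+1}}(\bar Z^j_{t_{k-1},r})^*\phi_r^*b_j\,dr
 =\phi_{t_{k-1}}^*\int_{t_k}^{t_{k+1}}(\bar\Phi^j_{t_{k-1},r})^*b_j\,dr.
\end{equation}
The two expressions agree by \ref{R2}. The flow is restarted one block before
the integration begins, which gives it time to mix.

\begin{lemma}\label{lem:martingale}
For each $n\ge1$, let $\mathcal Z_n$ be a family of at most $2^{5dn}$ adapted
$\R^d$-valued processes. Then, for all $1\le j\le n$, $Z\in\mathcal Z_n$,
$\ell\in\{0,1\}$ and $1\le k_1<k_2\le1/\tau_j$,
\[
 \Big|\sum_{k_1\le k<k_2}\nabla^\ell Y_{j,k}(Z_{t_{k-1}})\Big|
 \le\bC\sqrt n\,\lambda_j^{\ell-\gamma}\sqrt{\tau_j(t_{k_2}-t_{k_1})}.
\]
\end{lemma}

\begin{proof}
Let $\bC$ be the smallest constant for which all these inequalities hold. We
bound its moments on $\Omega_M$. Let
$G_{j,k}:=\{\|\bB\|_{[t_{k-1},t_{k+1}]}\le1\}$. There is a deterministic $j_M$
such that $\Omega_M\subset G_{j,k}$ for all $j\ge j_M$ and all $k$. For
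$j<j_M$, the inequalities hold on $\Omega_M$ with a deterministic constant, by
Lemma~\ref{lem:pathwise} and \ref{R1}. For $j\ge j_M$, set
\[
 \zeta_{j,k}:=\ind_{G_{j,k}}\int_{t_k}^{t_{k+1}}(\bar\Phi^j_{t_{k-1},r})^*b_j\,dr,
 \qquad
 \bar\zeta_{j,k}:=\EE^{t_{k-1}}\zeta_{j,k}.
\]
On $\Omega_M$, we have
$Y_{j,k}=\phi_{t_{k-1}}^*\bar\zeta_{j,k}+\phi_{t_{k-1}}^*(\zeta_{j,k}-\bar\zeta_{j,k})$.

By \eqref{eq:F-mean}, the variable
$S:=\sum_{j,k}\lambda_j\tau_j^{-1}\|\bar\zeta_{j,k}\|_{C^1}$ has moments of all
orders. On $\Omega_M$, the terms $\phi_{t_{k-1}}^*\bar\zeta_{j,k}$ therefore
contribute at most $C_MS\tau_j\lambda_j^{-1}$ to the sum. This is sufficient,
since $\lambda_j^{-1}\le\lambda_j^{\ell-\gamma}$ and
$\tau_j\le t_{k_2}-t_{k_1}$.

For the remaining terms, put
\[
 D_k:=\ind_{\Omega_M(t_{k-1})}\,
 \nabla^\ell\big[\phi_{t_{k-1}}^*(\zeta_{j,k}-\bar\zeta_{j,k})\big](Z_{t_{k-1}}).
\]
This variable is $\mathcal F_{t_{k+1}}$-measurable. It is a bounded
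$\mathcal F_{t_{k-1}}$-measurable linear function of
$\zeta_{j,k}-\bar\zeta_{j,k}$, so $\EE^{t_{k-1}}D_k=0$. By \eqref{eq:F-size},
$|D_k|\le C_M\tau_j\lambda_j^{\ell-\gamma}$. We apply the Azuma--Hoeffding
inequality to each coordinate, separately for even and odd $k$. For $y>0$,
\[
 \PP\Big(\Big|\sum_{k_1\le k<k_2}D_k\Big|
 >y\sqrt n\,\tau_j\lambda_j^{\ell-\gamma}\sqrt{k_2-k_1}\Big)\le Ce^{-c_My^2n}.
\]
For a given $n$, there are at most $e^{Cn}$ choices of $(j,\ell,Z,k_1,k_2)$.
Summing over these choices and over $n$ shows that the supremum of the
normalised sums has Gaussian tails. Since
$\tau_j\sqrt{k_2-k_1}=\sqrt{\tau_j(t_{k_2}-t_{k_1})}$, the lemma follows.
\end{proof}

We shall pass from blocks to general intervals as follows. Any
$[s,t]\subset[0,1]$ is a union of blocks $[t_k,t_{k+1}]$ with $k\ge1$ and of at
most two further pieces of length at most $\tau_j\wedge(t-s)$. We estimate
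these pieces by \eqref{eq:trivial}. The resulting bounds involve the quantity
\begin{equation}\label{eq:min}
 \mathfrak m_j(h):=\min\{h,\sqrt{\tau_jh}\}\le\tau_j^{1-\theta}h^\theta,
 \qquad\theta\in[\tfrac12,1].
\end{equation}

\subsection{The averaged field}

Put $A^n_{s,t}:=\int_s^t\phi_r^*b^n\,dr$. Let $\alpha:=1$ if $\gamma>0$, and
$\alpha:=\beta+\hat H$ if $\gamma<0$. In the second case,
$1/2<\alpha<1+\gamma\hat H<1$.

\begin{lemma}\label{lem:averaged}
Almost surely, $A^n$ converges uniformly to a limit $A$. There exists
$\eta_0\in(0,1/2]$ such that, for all $n$, $s\le t$ and $z$,
\begin{align}
 \|A_{s,t}\|_\infty&\le\bC\|b\|_{\mathcal C^\gamma}(t-s)^\alpha,&
 \|A_{s,t}-A^n_{s,t}\|_\infty&\le\bC2^{-\varrho n}(t-s)^\alpha,\label{eq:A}\\
 |Z^n_{s,t}(z)-z|&\le\bC(t-s)^\alpha,&
 |Z^n_{s,t}(z)-z-A^n_{s,t}(z)|&\le\bC(t-s)^{1+\eta_0}.\label{eq:Z}
\end{align}
The field $\mathcal A$ of Section~\ref{sec:framework} is well defined, and
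$\mathcal A_{s,t}=(\phi_s^{-1})^*A_{s,t}$.
\end{lemma}

\begin{proof}
Since $A$ is linear in $b$, the dependence on $\|b\|_{\mathcal C^\gamma}$ in
\eqref{eq:A} follows by normalisation.

Suppose that $\gamma>0$. Then $\phi_r^*b^n$ is bounded by $\bC$ in
$\mathcal C^\gamma$, and $\|\phi_r^*(b-b^n)\|_\infty\le\bC2^{-\gamma n}$. This
gives all four estimates, with $\eta_0=\gamma\wedge\frac12$.

Suppose that $\gamma<0$, and put $A^{(j)}_{s,t}:=\int_s^t\phi_r^*b_j\,dr$. Now
$\bar b_j=0$, so $Y_{j,k}=A^{(j)}_{t_k,t_{k+1}}$. Apply
Lemma~\ref{lem:martingale} with $n=j$ to the constant processes with values in
the grid
\[
 \mathcal N_n:=2^{-5n}\Z^d\cap[0,1)^d.
\]
By \eqref{eq:trivial} and periodicity, replacing an arbitrary point by a
nearest grid point changes $\nabla^\ell A^{(j)}_{s,t}$ by at most
$\bC\lambda_j^{\ell-\gamma-4}(t-s)$. Since $\hat H>1/4$, we have
$\lambda_j^{-4}\le C\sqrt{\tau_j}$. Consequently,
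\[
 \|\nabla^\ell A^{(j)}_{s,t}\|_\infty
 \le\bC\sqrt{j+1}\,\lambda_j^{\ell-\gamma}\,\mathfrak m_j(t-s),\qquad\ell\in\{0,1\}.
\]
We use \eqref{eq:min} with $\theta=\alpha$ for $\ell=0$, and with
$\theta=\beta$ for $\ell=1$. Since
$\tau_j^{1-\alpha}\le C\lambda_j\tau_j^{1-\beta}$, \eqref{eq:exponents} gives
\[
 \|A^{(j)}_{s,t}\|_\infty\le\bC2^{-\varrho j}(t-s)^\alpha,\qquad
 \|\nabla A^{(j)}_{s,t}\|_\infty\le\bC2^{-\varrho j}(t-s)^\beta.
\]
Summing over $j$ proves \eqref{eq:A}. It also gives
$\|\nabla A^n_{s,t}\|_\infty\le\bC(t-s)^\beta$.

Let $y$ be a trajectory of $Z^n$. It is Lipschitz, and $y_t-y_s$ is the limit
of the Riemann sums of $\Xi_{s,t}:=A^n_{s,t}(y_s)$. Since $\alpha+\beta>1$, the
sewing lemma gives
\[
 |y_t-y_s-A^n_{s,t}(y_s)|\le\bC[y]_\alpha(t-s)^{\alpha+\beta},
\]
where the seminorm is taken on $[s,t]$. On intervals whose length $h$ satisfies
$\bC h^\beta\le1/2$, we absorb the right-hand side and obtain
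$[y]_\alpha\le\bC$. Joining such intervals costs a power of $\bC$. This proves
\eqref{eq:Z}, with $\eta_0=(\alpha+\beta-1)\wedge\frac12$.

Finally, periodic fields that are bounded in $\mathcal C^\gamma$ and converge
to $b$ as distributions converge in $\mathcal C^{\gamma'}$ for every
$\gamma'<\gamma$. We apply the first bound in \eqref{eq:A} to the differences,
with $\gamma'$ close to $\gamma$. Together with
$\phi_{s,r}^*=(\phi_s^{-1})^*\phi_r^*$, this gives the last assertion.
\end{proof}

\subsection{Lipschitz estimates}

For $0\le j\le n$, define
\[
 L^{n,j}_t(x):=\int_0^t\nabla(\phi_r^*b_j)(Z^n_r(x))\,dr,\qquad
 L^n:=\sum_{j\le n}L^{n,j},\qquad
 \Lambda_n:=\sup_{s\le t}\|\nabla Z^n_{s,t}\|_\infty.
\]
The Jacobian $J=\nabla Z^n(x)$ solves $dJ=dL^n(x)\,J$.

\begin{proposition}\label{prop:lip}
Almost surely, for all $n\ge1$ and $0\le j\le n$,
\begin{equation}\label{eq:L}
 \sup_x\,[L^{n,j}(x)]_\beta\le C(\omega)\sqrt n\,\lambda_j^{-2\varrho},
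 \qquad
 \Lambda_n\le\exp\big(C(\omega)\,n^{1/(2\beta)}\big).
\end{equation}
In particular, $\Lambda_n2^{-cn}\to0$ for every $c>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: comparison with the regularising flow.}
Fix $1\le j\le n$, an index $k\ge1$ and $r\in[t_k,t_{k+1}]$. We drop the index
$j$ from $\lambda,\mu,\tau$ and write
\[
 z:=Z^n_{t_{k-1}}(x),\qquad \bar Z:=\bar Z^j_{t_{k-1},r},\qquad g:=\phi_r^*b_j.
\]
We claim that
\begin{equation}\label{eq:compare}
 \big|\nabla g(Z^n_r(x))-\nabla(\bar Z^*g)(z)\big|\le\bC\lambda^{-2\varrho}.
\end{equation}

If $\gamma<0$, then $\bar Z$ is the identity. By \eqref{eq:trivial} and
\eqref{eq:Z}, the left-hand side is at most $\bC\lambda^{2-\gamma}\tau^\alpha$.
Since $\lambda\tau^{\hat H}\le1$ and $\beta>1/2$, we have
$\lambda^{2-\gamma}\tau^\alpha\le\lambda^{1-\gamma}\tau^\beta
\le\lambda^{1-\gamma}\tau^{1-\beta}$. Now \eqref{eq:exponents} gives the claim.

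If $\gamma>0$, then $\|b^n-\bar b_j\|_\infty\le C\mu^{-\gamma}$. On $\Omega_M$,
the fields $\phi_v^*\bar b_j$ have Lipschitz constant at most
$C_M\lambda^{1-\gamma}\le C_M/\tau$. Gr\"onwall's inequality therefore gives
$|Z^n_r(x)-\bar Z(z)|\le\bC\tau\mu^{-\gamma}$, and so
\[
 |\nabla g(Z^n_r(x))-\nabla g(\bar Z(z))|
 \le\bC\lambda^{2-\gamma}\tau\mu^{-\gamma}\le\bC\lambda^{2(1-\gamma)+\eps}\tau.
\]
Moreover,
\[
 \nabla(\bar Z^*g)=(\nabla\bar Z)^{-1}(\nabla g\circ\bar Z)\nabla\bar Z
 +\nabla\big[(\nabla\bar Z)^{-1}\big]\,g\circ\bar Z.
\]
By Lemma~\ref{lem:pathwise} with $\psi=\phi$, and by \eqref{eq:trivial}, this
differs from $\nabla g\circ\bar Z$ by at most $\bC\lambda^{2(1-\gamma)}\tau$.
Again \eqref{eq:exponents} gives the claim.

\smallskip\noindent\emph{Step 2: starting points on the grid.}
Integrating \eqref{eq:compare} over the block, we obtain
\[
 \big|L^{n,j}_{t_{k+1}}(x)-L^{n,j}_{t_k}(x)-\nabla Y_{j,k}(Z^n_{t_{k-1}}(x))\big|
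 \le\bC\tau_j\lambda_j^{-2\varrho}.
\]
Apply Lemma~\ref{lem:martingale} to the adapted processes $Z^n(x)$ with
$x\in\mathcal N_n$. For these $x$ and all $s<t$, it gives
\begin{equation}\label{eq:grid}
 \begin{split}
 |L^{n,j}_t(x)-L^{n,j}_s(x)|
 &\le\bC\sqrt n\,\lambda_j^{1-\gamma}\,\mathfrak m_j(t-s)+\bC\lambda_j^{-2\varrho}(t-s)\\
 &\le\bC\sqrt n\,\lambda_j^{-2\varrho}(t-s)^\beta,
 \end{split}
\end{equation}
by \eqref{eq:min} and \eqref{eq:exponents}. For $j=0$, this bound follows
directly from \eqref{eq:trivial}.

\smallskip\noindent\emph{Step 3: all starting points.}
Let $T_n$ be the first time at which $\|\nabla Z^n_t\|_\infty=2^n$, and let
$T_n:=1$ if there is no such time. If $|x-x'|\le\sqrt d\,2^{-5n}$ and
$s<t\le T_n$, then the increments over $[s,t]$ of $L^{n,j}(x)$ and
$L^{n,j}(x')$ differ by at most
\[
 \bC\lambda_j^{2-\gamma}\,2^{-4n}(t-s)\le\bC\lambda_j^{-1}(t-s).
\]
Here we used $\gamma>-1$ and $j\le n$. By periodicity, \eqref{eq:grid}
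therefore holds for all $x\in\R^d$ on $[0,T_n]$. Summing over $j$ gives
$[L^n(x)]_\beta\le\bC\sqrt n$ on this interval, and \eqref{eq:young} yields
\begin{equation}\label{eq:J}
 \sup_{t\le T_n}\big\|(\nabla Z^n_t)^{\pm1}\big\|_\infty
 \le\exp\big(C(\omega)\,n^{1/(2\beta)}\big).
\end{equation}
Since $2\beta>1$, the right-hand side is smaller than $2^n$ for large $n$.
Hence $T_n=1$ for all but finitely many $n$. The remaining values of $n$ are
covered by enlarging $C(\omega)$. Finally,
$Z^n_{s,t}=Z^n_t\circ(Z^n_s)^{-1}$, so \eqref{eq:J} gives the bound on
$\Lambda_n$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We work on the event of full probability on which the estimates of
Section~\ref{sec:apriori} hold. Given a path $X$, put $y_t:=\phi_t^{-1}(X_t)$.
Then $\phi_{s,t}^{-1}(X_t)=\phi_s(y_t)$ and
$\mathcal A_{s,t}(X_s)=\nabla\phi_s(y_s)A_{s,t}(y_s)$. By \eqref{eq:A},
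$|A_{s,t}|^2=O((t-s)^{2\alpha})$ with $2\alpha>1$. Taylor expansions of
$\phi_s$ and $\phi_s^{-1}$ therefore show that $X$ is a solution if and only
if, for some $\eta>0$,
\begin{equation}\label{eq:germ}
 y_t-y_s=A_{s,t}(y_s)+O\big((t-s)^{1+\eta}\big).
\end{equation}
Existence, uniqueness and stability all rest on one comparison.

\begin{lemma}\label{lem:telescope}
Let $y$ be a path on $[s_0,T]\subset[0,1]$, and let $\tilde A_{s,t}$ be vector
fields. Let $h\in(0,1]$ and $\eta\in(0,\eta_0]$. Suppose that, whenever
$0\le t-s\le h$,
\[
 |y_t-y_s-\tilde A_{s,t}(y_s)|\le K(t-s)^{1+\eta},\qquad
 \|\tilde A_{s,t}-A^n_{s,t}\|_\infty\le\delta\,(t-s)^{1/2}.
\]
Then
\[
 \sup_{t\in[s_0,T]}|y_t-Z^n_{s_0,t}(y_{s_0})|
 \le2\Lambda_n\big((K+\bC)h^\eta+\delta h^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Divide $[s_0,t]$ into at most $2/h$ intervals $[r_i,r_{i+1}]$ of length at most
$h$. By \eqref{eq:Z} and the hypotheses,
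\[
 |y_{r_{i+1}}-Z^n_{r_i,r_{i+1}}(y_{r_i})|\le(K+\bC)h^{1+\eta}+\delta h^{1/2}.
\]
It remains to use the Lipschitz constant $\Lambda_n$ in each term of the
identity
\[
 y_t-Z^n_{s_0,t}(y_{s_0})=\sum_i\Big[Z^n_{r_{i+1},t}(y_{r_{i+1}})
 -Z^n_{r_{i+1},t}\big(Z^n_{r_i,r_{i+1}}(y_{r_i})\big)\Big].\qedhere
\]
\end{proof}

\subsection{Existence}

\paragraph{Convergence of the truncated flows.}
Let $n'\ge n$. Apply Lemma~\ref{lem:telescope} to a trajectory of $Z^{n'}$,
with $\tilde A=A^{n'}$, $\eta=\eta_0$ and $h=2^{-\varrho n}$. By
Lemma~\ref{lem:averaged}, we may take $K=\bC$ and $\delta=\bC2^{-\varrho n}$.
With $c:=\varrho\eta_0/2$, Proposition~\ref{prop:lip} gives
\begin{equation}\label{eq:cauchy}
 \sup_{s\le t}\|Z^{n'}_{s,t}-Z^n_{s,t}\|_\infty
 \le\bC\Lambda_n2^{-\varrho\eta_0n}\le C(\omega)2^{-cn}.
\end{equation}
So $Z^n$ converges uniformly to a continuous flow $Z$. The bounds \eqref{eq:Z}
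pass to the limit, and hence every trajectory of $Z$ satisfies \eqref{eq:germ}.
Thus $\Phi_{s,t}:=\phi_t\circ Z_{s,t}\circ\phi_s^{-1}$ consists of solutions.
It has the stated measurability, because it is the almost sure limit of the
flows with the smooth drifts $b^n$.

\paragraph{Differentiability.}
For $j\le n$, let $n_j:=\min\{n,\lceil4/c\rceil(j+1)\}$, so that $n_j\ge j$. If
$n_j<n$, then \eqref{eq:trivial} and \eqref{eq:cauchy} give
\[
 [L^{n,j}(x)-L^{n_j,j}(x)]_\beta\le C(\omega)\lambda_j^3\,2^{-cn_j}\le C(\omega)\lambda_j^{-1}.
\]
We combine this with \eqref{eq:L} at level $n_j$ and obtain
\[
 \sup_{n\ge j}\,\sup_x\,[L^{n,j}(x)]_\beta\le C(\omega)\sqrt{j+1}\,\lambda_j^{-2\varrho}.
\]
For each fixed $j$, $L^{n,j}(x)$ converges in $C^\beta$ as $n\to\infty$,
uniformly in $x$, by \eqref{eq:cauchy}. Since the last bound is summable in
$j$, the same is true of $L^n(x)$. By the continuity of linear Young equations,
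$\nabla Z^n_t(x)$ and its inverse converge uniformly in $(t,x)$. So $Z_{0,t}$
is $C^1$ with invertible derivative. It is a bounded perturbation of the
identity, hence proper, and hence a diffeomorphism of $\R^d$. The same then
holds for $Z_{s,t}=Z_{0,t}\circ Z_{0,s}^{-1}$ and for $\Phi_{s,t}$.

\subsection{Uniqueness}

Let $y$ be any path on $[s_0,T]$ that satisfies \eqref{eq:germ}. We may assume
that $\eta\le\eta_0$. For large $n$, Lemma~\ref{lem:telescope} applies with
$\tilde A=A$, $h=2^{-\varrho n}$, $\delta=\bC2^{-\varrho n}$, and a constant
$K$ that depends on $y$ but not on $n$. It gives
\[
 \sup_t|y_t-Z^n_{s_0,t}(y_{s_0})|\le2(K+\bC)\Lambda_n2^{-\varrho\eta n}.
\]
The right-hand side tends to zero by Proposition~\ref{prop:lip}. Hence
$y_t=Z_{s_0,t}(y_{s_0})$. The exceptional null set does not depend on $y$, so
this completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:stability}}

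After decreasing $\gamma$ slightly, we may assume that
$e_i:=\|b^{(i)}-b\|_{\mathcal C^\gamma}\to0$. Let $A^{(i)}$ and $Z^{(i)}$ now
denote the averaged field and the transformed flow of $b^{(i)}$. By
Lemma~\ref{lem:averaged} and linearity, there is a tight sequence of random
variables $\bC_i$ such that
\[
 |Z^{(i)}_{s,t}(z)-z-A^{(i)}_{s,t}(z)|\le\bC_i(t-s)^{1+\eta_0},\qquad
 \|A^{(i)}_{s,t}-A_{s,t}\|_\infty\le\bC_ie_i(t-s)^{1/2}.
\]
Lemma~\ref{lem:telescope}, with $h=2^{-\varrho n}$, and \eqref{eq:cauchy} give
\[
 \sup_{s\le t}\|Z^{(i)}_{s,t}-Z_{s,t}\|_\infty
 \le C(\omega)(1+\bC_i)2^{-cn}+2\Lambda_n2^{\varrho n/2}\bC_ie_i.
\]
By tightness, we can choose $n$ so that the first term is small with high
probability, uniformly in $i$. For this $n$, the second term tends to zero in
probability as $i\to\infty$. Conjugating with $\phi$ finishes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:space}}\label{sec:space}

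\paragraph{Localisation.}
Let $U_R(z)$ denote the open ball with centre $z$ and radius $R$. Choose smooth
cut-offs $\chi_0,\chi$ with values in $[0,1]$ as follows. The function $\chi_0$
equals one on $U_{2R}(z)$ and is supported in $U_{3R}(z)$. The function $\chi$
equals one on $U_{3R}(z)$ and is supported in $U_{4R}(z)$. Consider the drift
$\chi b$ and the $m+d$ vector fields
\[
 \chi V_1,\ldots,\chi V_m,\qquad(1-\chi_0)\partial_1,\ldots,(1-\chi_0)\partial_d.
\]
Extend them with period $10R$ from the cube centred at $z$. The value of the
period plays no role in the previous sections. Drive the last $d$ fields by an
independent fractional Brownian motion $B'$.

Where $\chi_0<1$, the added fields span $\R^d$. Near any other point, $\chi$
equals one. So Assumption~\ref{ass:V} holds with the same $N$, and
Theorem~\ref{thm:main} applies to the localised equation.

On $U_{2R}(z)$, the localised and the original coefficients agree, and the
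added fields vanish. For small $t-s$, the two equations therefore have the same
$\phi_{s,t}^{\pm1}$ on $U_R(z)$. The same holds for $\mathcal A_{s,t}$, as we
see by multiplying smooth approximations of $b$ by $\chi$. In particular,
$\mathcal A$ is well defined for the original equation, and the two equations
have the same solutions inside $U_R(z)$.

Take $z=0$ and $R=1,2,\ldots$. We obtain existence and uniqueness up to the
exit time of every ball, for almost every $(B,B')$. By Fubini's theorem, this
holds for almost every $B$. Until it leaves $U_R(0)$, the solution is a limit
of solutions with smooth drifts that do not depend on $B'$ inside $U_{2R}(0)$.
It is therefore adapted to $B$.

\paragraph{Non-explosion.}
Let $V_i\in C_b^\infty$ and $b\in\mathcal C^\gamma(\R^d;\R^d)$. If $\gamma>0$,
then $\phi_t^*b$ is bounded by \ref{R1}, and there is no explosion.

Suppose instead that the $V_i$ are uniformly elliptic. We localise with $R=1$
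around each point $z$ of the lattice $d^{-1/2}\Z^d$, always with the same $B'$
and with translates of the same cut-offs. The localised coefficients satisfy
bounds that are uniform in $z$. They are also uniformly elliptic, so the
constant in \eqref{eq:subell} is uniform in $z$. By \eqref{eq:Z} and \ref{R1},
all solutions of the localised equation satisfy
\[
 |X_t-X_s|\le\bC_z(t-s)^{1/p},
\]
where the moment bounds of Notation~\ref{not:C} hold uniformly in $z$. For
$q>pd$, the series $\sum_z(1+|z|)^{-q/p}\,\EE[\bC_z^q\ind_{\Omega_M}]$
converges. Hence $\bC_z\le C(\omega)(1+|z|)^{1/p}$ for all $z$, almost surely.

Every point $x$ is within distance $1/2$ of the lattice. A solution at $x$
therefore needs a time of at least $c(\omega)/(1+|x|)$, with $c(\omega)>0$, to
move a distance $1/2$. After $i$ such moves, $|X|\le|X_0|+i/2$. Since the
harmonic series diverges, there is no explosion.\qed

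\subsection{Proof of Proposition~\ref{prop:example}}

The argument is the classical Peano mechanism, used for degenerate equations
in \cite{Ch18}. Taking the bracket of $V_2$ with $V_1$ a total of $N-1$ times
gives $(N-1)!\,\partial_2$, so Assumption~\ref{ass:V} holds. Put
\[
 M_t:=\int_0^t(B^1_r)^{N-1}\,d\bB^2_r,\qquad f(v):=\operatorname{sgn}(v)|v|^\gamma.
\]
The solutions starting at the origin are the paths $X_t=(B^1_t,y_t+M_t)$, where
\[
 \dot y_t=f(y_t+M_t),\qquad y_0=0.
\]
Up to a constant factor, $M$ is an iterated integral of order $N$. Hence
$|M_t|\le C(\omega)t^{NH'}$ for every $H'<H$.

Let $a:=1/(1-\gamma)$, so that $a<NH$ and $a\gamma=a-1$. Choose $c>0$ with
$ca\le(c/2)^\gamma$. On a random interval $[0,t_0]$ with $t_0>0$, we have
$|M_t|\le ct^a/2$. On this interval,
\[
 f(ct^a+M_t)\ge(c/2)^\gamma t^{a-1}\ge\frac d{dt}(ct^a).
\]
So $ct^a$ is a subsolution, and similarly $-ct^a$ is a supersolution. The
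maximal solution is therefore at least $ct^a$ on $[0,t_0]$, and the minimal
solution is at most $-ct^a$ there. Both are adapted, since their values at time
$t$ are semicontinuous functions of $M|_{[0,t]}$.\qed

\section{Concluding remarks}\label{sec:conclusion}

The argument uses the noise only through a Brownian component on short windows,
and it uses H\"ormander's condition only through \eqref{eq:subell}. This is why
one proof covers all $N$ and all $H\in(1/4,1/2]$. It leaves the following
questions unanswered.
\begin{enumerate}[label=(\roman*)]
\item For $N\ge2$, we do not know whether uniqueness can fail when
$\max\{0,1-1/(NH)\}\le\gamma\le1-1/(2NH)$.
\item For $H>1/2$, no Brownian motion can be split off the noise. The case
$N=1$ is treated in \cite{DG}, but our proof says nothing about $N\ge2$.
\item If brackets with a smooth drift are needed to span $\R^d$, then an
arbitrary $b$ can cancel that drift. An extension to this case would need a
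structural condition on $b$, as in \cite{CHM}.
\end{enumerate}

\end{document}
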